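\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\LA}{\mathcal L_A}
\newcommand{\FA}{\mathcal F_A}
\newcommand{\C}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\SD}{\mathcal S_{\Omega,\sigma}}

\begin{document}

\title[Boundary regularity for Abreu's equation]{Boundary regularity for Abreu's equation on smooth convex domains in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the boundary regularity predicted by Donaldson for Abreu's equation on smooth strictly convex planar domains, find the boundary expansion of the solution, and show that his boundary value problem is solvable exactly for stable data.
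\end{abstract}

\maketitle

\section{\bf Introduction}

A toric K\"ahler metric is described by a convex function $u$ on a polytope (\cite{Gu}). Abreu \cite{Ab} computed its scalar curvature, and prescribing this curvature leads to the equation
\begin{equation}\label{abreu}
S(u):=-\sum_{i,j}\frac{\p^2u^{ij}}{\p x_i\p x_j}=A,
\end{equation}
where $(u^{ij})$ is the inverse of the Hessian of $u$. In \cite{D1}, Donaldson related the solvability of \eqref{abreu} to a stability condition. In \cite{D2}, he posed a boundary value problem for \eqref{abreu} on a bounded convex domain $\Omega$ with a boundary measure $d\sigma$. It is attached to the functional
$$
\FA(u)=-\int_\Omega\log\det(u_{ij})\,d\mu+\LA(u),\qquad
\LA(u)=\int_{\p\Omega}u\,d\sigma-\int_\Omega Au\,d\mu ,
$$
where $d\mu$ is Lebesgue measure. He considered two cases: $\Omega$ is a simple polytope, or $\Omega$ is smooth and strictly convex and $d\sigma$ has a smooth positive density $\sigma$. In each case he defined a class $\SD$ of convex functions which behave like $\sigma^{-1}d\log d$, where $d$ is the distance to $\p\Omega$. He described the following statement as likely and left it open.

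\begin{conjecture}[Donaldson \cite{D2}, Section 1]\label{conj}
A minimizer of $\FA$ among the smooth convex functions on $\Omega$ with $L^1$ boundary values belongs to $\SD$.
\end{conjecture}

Much is known for polytopes. Donaldson \cite{D3} solved the boundary value problem on stable polygons with $A$ constant, and Chen-Li-Sheng \cite{CLS3} treated extremal metrics on toric surfaces. In higher dimensions one has the estimates of Chen-Cheng \cite{CC}. Zhou \cite{Z2} studied the interior regularity of minimizers on polygons, and Rubin \cite{R} studied the Monge-Amp\`ere equation with the same boundary behavior.

For smooth domains there is no compact toric manifold in the background, and every eigenvalue of the Hessian blows up at the boundary. Donaldson \cite{D2} proved interior estimates for solutions in $\SD$ in dimension two. Chen-Li-Sheng \cite[Proposition 6.2]{CLS2} proved that such a solution can exist only for uniformly stable data. Problems in which the boundary values of $u$ are prescribed were solved in \cite{CLS1}, \cite{Z1} and \cite{Le}. None of these results gives a solution in $\SD$.

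Here we settle the case of smooth domains in dimension two. From now on $\Omega\subset\mathbb R^2$ is a bounded convex domain whose boundary is smooth with curvature $\kappa>0$, the density $\sigma$ with respect to arc length is smooth and positive, and $A\in C^\infty(\bar\Omega)$. No sign condition is imposed on $A$. Smooth coordinates $(\xi,\eta)$ near a boundary point are called \emph{adapted} if $\p\Omega=\{\xi=0\}$ and the inward normal derivative of $\xi$ is $\sigma^{-1}$.

\begin{theorem}\label{thm-reg}
Every minimizer $u$ of $\FA$ solves \eqref{abreu} and belongs to $\SD$. In any adapted coordinates,
\begin{equation}\label{expansion}
u=\xi\log\xi-\xi\log|\log\xi|+b_0(\eta)+b_1(\eta)\xi+R,
\end{equation}
where $b_0,b_1$ are smooth and, for all $p,q\geq0$ and small $\xi$,
\begin{equation}\label{remainder}
|\p_\xi^p\p_\eta^qR|\leq C_{p,q}\,\xi^{1-p}\,\frac{\log|\log\xi|}{|\log\xi|}.
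\end{equation}
\end{theorem}

Thus Conjecture \ref{conj} holds for smooth planar domains. The second term of \eqref{expansion} is the same for all $\Omega,\sigma,A$. It shows that $u-\xi\log\xi$ is never Lipschitz, whereas along the edges of a polygon this difference is smooth.

We call $(\Omega,\sigma,A)$ \emph{stable} if $\LA$ vanishes on affine functions and is positive on all other convex functions in $C(\bar\Omega)$.

\begin{theorem}\label{thm-ex}
The following are equivalent:
\begin{enumerate}
\item $(\Omega,\sigma,A)$ is stable;
\item $(\Omega,\sigma,A)$ is uniformly stable;
\item $\FA$ has a minimizer;
\item the equation \eqref{abreu} has a solution in $\SD$.
\end{enumerate}
The solution is unique up to the addition of an affine function.
\end{theorem}

When $A\geq0$, stability can be checked on the functions $\max(\ell,0)$ with $\ell$ affine (Theorem \ref{thm-chord}).

\begin{remark}
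We work in isothermal coordinates for the metric $(u_{ij})$. For $A=0$ they give Joyce's construction (\cite{J}, \cite{D4}); see also Weber \cite{W}. The main task here is to control these coordinates at the boundary for a solution about which only integral information is known. For the first estimate we use a truncation of convex functions due to Li-Lian-Sheng \cite{LLS}. The method is two-dimensional, and we do not prove Conjecture \ref{conj} in higher dimensions.
\end{remark}

Section \ref{sec-pre} contains the definitions and a notion of weak solution. Section \ref{sec-conv} shows that weak solutions are H\"older continuous on $\bar\Omega$. In Section \ref{sec-det} we construct a weak solution and bound its Hessian determinant. Section \ref{sec-iso} deals with the isothermal coordinates. The two theorems are proved in Section \ref{sec-proof}, and the criterion for $A\geq0$ in Section \ref{sec-chord}.

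\section{\bf Preliminaries}\label{sec-pre}

Repeated indices are summed. The letters $c,C$ denote positive constants which may change from line to line. We write $\nu$ for the outer unit normal, $dl$ for arc length and $|\Omega|$ for the area. Assume $0\in\Omega$, and fix $\psi\in C^\infty(\bar\Omega)$ with $\psi|_{\p\Omega}=0$ and $D^2\psi\geq I$. Then $cd\leq-\psi\leq Cd$.

Put $w=(\det D^2u)^{-1}$. The cofactor matrix of a Hessian is divergence free, so \eqref{abreu} is equivalent to
\begin{equation}\label{abreu-w}
u^{ij}w_{ij}=-Aw .
\end{equation}

\begin{defn}[\cite{D2}, Definition 2]\label{def-S}
The class $\SD$ consists of the convex functions $u\in C(\bar\Omega)\cap C^\infty(\Omega)$ with positive definite Hessian and with the following property. Near each boundary point there are adapted coordinates in which
$$
\p_\xi^p\p_\eta^q(u-\xi\log\xi)=o(\alpha_p(\xi))\quad\text{as }\xi\to0,\qquad p\geq1,\ p+q\leq3,
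$$
where $\alpha_1=|\log\xi|$, $\alpha_2=\xi^{-1}$ and $\alpha_3=\xi^{-2}$.
\end{defn}

\subsection{Uniform stability}
We write points of $\Omega$ as $t\theta$ with $0\leq t<1$ and $\theta\in\p\Omega$. Then $d\mu$ is comparable to $t\,dt\,d\sigma$. The boundary values of a convex function $v$ on $\Omega$ are $v(\theta)=\lim_{t\to1}v(t\theta)$. Set
\begin{align*}
\C_*&=\{v\text{ convex on }\Omega:\ v|_{\p\Omega}\in L^1(d\sigma)\},\\
\C&=\{v\in\C_*\cap C^\infty(\Omega):\ D^2v>0\}.
\end{align*}
By a minimizer of $\FA$ we mean a minimizer in $\C$. We say that $v$ is \emph{normalized} if $v\geq v(0)=0$. In that case $v(t\theta)$ is nondecreasing in $t$, so
\begin{equation}\label{collar}
\int_{\Omega\setminus t\Omega}v\,d\mu\leq C(1-t)\int_{\p\Omega}v\,d\sigma,\qquad 0\leq t<1 .
\end{equation}

\begin{defn}
$(\Omega,\sigma,A)$ is \emph{uniformly stable} if $\LA$ vanishes on affine functions and there is $\lambda>0$ such that $\LA(v)\geq\lambda\int_{\p\Omega}v\,d\sigma$ for all normalized $v\in\C_*$.
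\end{defn}

Approximation of $v$ by $v(t\,\cdot)$ shows that this is Condition 1 of \cite{D2}. The next lemma is standard (cf. \cite[Section 5.2]{D1}).

\begin{lemma}\label{lem-compact}
Let $v_k\in\C_*$ be normalized with $\int_{\p\Omega}v_k\,d\sigma\leq C$. A subsequence converges, locally uniformly and in $L^1(\Omega)$, to a normalized $v\in\C_*$, and along it $\LA(v)\leq\liminf\LA(v_k)$.
\end{lemma}
\begin{proof}
By \eqref{collar} the $v_k$ are bounded in $L^1$, so they are locally uniformly Lipschitz. This gives local uniform convergence, and \eqref{collar} then gives convergence in $L^1$. For $t<1$ we have $\int v(t\theta)\,d\sigma\leq\liminf\int v_k(\theta)\,d\sigma$. Let $t\to1$.
\end{proof}

Let $v\in\C$ be normalized. Integrate $(-\psi-\delta)_+^2\Delta v$ by parts and let $\delta\to0$. This gives $\int_\Omega\psi^2\Delta v\,d\mu\leq C\int_{\p\Omega}v\,d\sigma$. Since $\log\det D^2v\leq2\log(\psi^2\Delta v)-4\log|\psi|$, for every $\epsilon>0$ we get
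\begin{equation}\label{entropy}
\int_\Omega(\log\det D^2v)_+\,d\mu\leq\epsilon\int_{\p\Omega}v\,d\sigma+C_\epsilon .
\end{equation}
Hence $\FA:\C\to(-\infty,+\infty]$ is well defined, and it is bounded below for uniformly stable data.

\subsection{Weak solutions}

\begin{defn}
A function $u\in\C$ is a \emph{weak solution} if $\LA(u)\leq2|\Omega|$ and
\begin{equation}\label{weak}
\int_\Omega u^{ij}f_{ij}\,d\mu\leq\LA(f)\quad\text{for all convex }f\in C^\infty(\bar\Omega).
\end{equation}
\end{defn}

Suppose that $\mathcal K\subset\C$ is invariant under multiplication by positive numbers and under addition of convex functions $f\in C^\infty(\bar\Omega)$. Let $u_k\in\mathcal K$ satisfy $\FA(u_k)\to\inf_{\mathcal K}\FA\in\mathbb R$. Comparing $u_k$ with $u_k+tf$, $t>0$, we find
\begin{equation}\label{min1}
\limsup_{k\to\infty}\int_\Omega\log\det\big(I+t(D^2u_k)^{-1}D^2f\big)\,d\mu\leq t\LA(f),
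\end{equation}
where the integrand is nonnegative. Comparing $u_k$ with $tu_k$, $t<1$, and then letting $t\to1$, we find
\begin{equation}\label{min2}
\limsup_{k\to\infty}\LA(u_k)\leq2|\Omega| .
\end{equation}

\begin{lemma}\label{lem-weak}
{\rm(a)} Minimizers of $\FA$, and solutions of \eqref{abreu} in $\SD$, are weak solutions.

{\rm(b)} If a weak solution exists, then the data are stable, and the weak solution is unique up to an affine function.

{\rm(c)} A weak solution with $\log w\in L^1(\Omega)$ is a minimizer.
\end{lemma}
\begin{proof}
(a) For a minimizer take $u_k=u$ in \eqref{min1} and \eqref{min2}, divide \eqref{min1} by $t$, and apply Fatou's lemma as $t\to0$. For a solution in $\SD$, Donaldson \cite[Corollary 1]{D2} proved that $\int u^{ij}f_{ij}\,d\mu=\LA(f)$ for convex $f\in C^\infty(\bar\Omega)$ and for $f=u$.

(b) By \eqref{weak}, $\LA$ vanishes on affine functions. A convex $f\in C(\bar\Omega)$ is a uniform limit of smooth convex functions. Hence $\LA(f)\geq\int\chi u^{ij}f_{ij}$ for every $\chi\in C_c^\infty(\Omega)$ with $0\leq\chi\leq1$, where $(f_{ij})$ is the Hessian measure. If $f$ is not affine, the right side is positive for some $\chi$.

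For $v\in\C$, apply \eqref{weak} to $v(t\,\cdot)$ and let $t\to1$. We obtain
\begin{equation}\label{weak2}
\int_\Omega u^{ij}v_{ij}\,d\mu\leq\LA(v).
\end{equation}
If $v$ is also a weak solution, then $\int(u^{ij}v_{ij}+v^{ij}u_{ij})\,d\mu\leq4|\Omega|$. The integrand is at least $4$, with equality only where $D^2u=D^2v$.

(c) We have $\log\det D^2v-\log\det D^2u\leq u^{ij}v_{ij}-2$. By \eqref{weak2}, the integral of the right side is at most $\LA(v)-\LA(u)$.
\end{proof}

\section{\bf Estimates of convex functions}\label{sec-conv}

Let $v\in\C_*$ be normalized. For $h>0$ define
$$
v_h=\sup\{\ell:\ \ell\text{ affine},\ \ell\leq v\text{ on }\Omega,\ \ell(0)\geq-h\}.
$$
The slopes of these $\ell$ are bounded, because $v$ is bounded near $0$. So $v_h$ is a Lipschitz convex function on $\mathbb R^2$, and $0\leq v_h\leq v$ on $\Omega$. Put
$$
K_v(t\theta)=t\,\p_t^+v(t\theta)-v(t\theta),
$$
where $\p_t^+$ is the right derivative. This function is nonnegative, locally bounded in $\Omega$ and nondecreasing in $t$. For smooth $v$ it equals $x\cdot\nabla v-v$.

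For polytopes, Li-Lian-Sheng \cite[Section 3]{LLS} showed that the passage from $v$ to $v_h$ decreases $\LA$ when $h$ is large. We need a quantitative form of their argument.

\begin{lemma}\label{lem-trunc}
We have $v_h=v$ on $\{K_v<h\}$. For all large $h$,
$$
\LA(v)-\LA(v_h)\geq c\int_\Omega(K_v-h)_+\,d\mu ,
$$
with $c$ independent of $h$.
\end{lemma}
\begin{proof}
Fix $\theta$. Put $g(t)=v(t\theta)$ and $t_h=\sup\{t<1:K_v(t\theta)\leq h\}$. Every supporting line of $g$ at a point of $(0,1)$ is the restriction of a supporting plane of $v$. Thus $v_h(t\theta)=g(t)$ for $t<t_h$.

If $t_h<1$, then $g$ has a supporting line at $t_h$ whose value at $0$ is $-h$. Any admissible $\ell$ lies above this line at $0$ and below it at $t_h$, hence below it for $t>t_h$. So $v_h(t\theta)$ coincides with this line for $t\geq t_h$. Since $((g+h)/t)'=(K_v-h)/t^2$ almost everywhere, in all cases
\begin{equation}\label{ray}
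(v-v_h)(t\theta)=t\int_0^t\big(K_v(\tau\theta)-h\big)_+\,\tau^{-2}\,d\tau .
\end{equation}
This is nondecreasing in $t$ and vanishes for $t<t_h$. Moreover $\inf_\theta t_h\to1$ as $h\to\infty$. Therefore, for large $h$,
$$
\int_\Omega|A|(v-v_h)\,d\mu\leq\frac12\int_{\p\Omega}(v-v_h)\,d\sigma .
$$
The lemma now follows from \eqref{ray} with $t=1$.
\end{proof}

The first consequence is the counterpart of a theorem of \cite{LLS}.

\begin{lemma}\label{lem-stab}
Stability and uniform stability are equivalent.
\end{lemma}
\begin{proof}
Uniform stability implies stability by \eqref{collar}. Suppose that the data are stable but not uniformly stable. Take normalized $v_k$ with $\int_{\p\Omega}v_k\,d\sigma=1$ and $\LA(v_k)\leq1/k$, and let $v$ be given by Lemma \ref{lem-compact}. Then $\LA(v)\leq0$ and $\int Av\,d\mu\geq1$, so $v\not\equiv0$. For large $h$, the function $v_h$ is continuous on $\bar\Omega$, normalized and nonzero, and $\LA(v_h)\leq0$. This contradicts stability.
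\end{proof}

\begin{theorem}\label{thm-holder}
A weak solution $u$ belongs to $C^\alpha(\bar\Omega)$ for every $\alpha<1$.
\end{theorem}
\begin{proof}
Normalize $u$. On the open set $\{K_u<h\}$ we have $u_h=u$. Applying \eqref{weak} to mollifications of $u_h$ gives $\LA(u_h)\geq2|\{K_u<h\}|$. Put $I(h)=\int_\Omega(K_u-h)_+\,d\mu$. By Lemma \ref{lem-trunc}, for almost every large $h$,
$$
cI(h)\leq2|\Omega|-2|\{K_u<h\}|=-2I'(h).
$$
Thus $I(h)$ decays exponentially, and $K_u\in L^q(\Omega)$ for all $q<\infty$.

For $z$ in a fixed small ball around $0$ we have $z\cdot\nabla u(x)-K_u(x)\leq u(z)\leq C$. Hence $|\nabla u|\leq C(1+K_u)$, and the theorem follows from Morrey's inequality.
\end{proof}

\section{\bf Estimates of the determinant}\label{sec-det}

The following local estimate is known (cf. \cite{CLS1}, \cite{Z1}). We include its short proof.

\begin{lemma}\label{lem-local}
Let $v$ be smooth on the closed unit disc, with $D^2v>0$ and $|\nabla v|+|S(v)|\leq M$. Then $\det D^2v(0)\leq C(M)$.
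\end{lemma}
\begin{proof}
Put $G=\log\det D^2v$ and $\zeta=1-|x|^2$. By \eqref{abreu-w}, $v^{ij}G_{ij}=S(v)+v^{ij}G_iG_j$. At a maximum point of $Z=G+2\log\zeta+\frac12|\nabla v|^2$ we have $G_i=-2\zeta_i/\zeta-v_kv_{ki}$. Substituting this, we get
$$
0\geq v^{ij}Z_{ij}=S(v)+\frac{2v^{ij}\zeta_i\zeta_j}{\zeta^2}+\frac{2v_k\zeta_k}{\zeta}-\frac{4v^{ii}}{\zeta}+\Delta v .
$$
In dimension two, $v^{ii}=\Delta v/\det D^2v$. So at this point either $\zeta\det D^2v\leq8$ or $\zeta\Delta v\leq C$. In both cases $\max Z\leq C$.
\end{proof}

\begin{theorem}\label{thm-weak}
For uniformly stable data there is a weak solution $u$ which solves \eqref{abreu} and satisfies
\begin{gather}
c\,d^{5/2}\leq w\leq Cd,\label{det}\\
\int_\Omega u^{ij}f_{ij}\,d\mu=\LA(f)\quad\text{for all }f\in C^\infty(\bar\Omega).\label{natural}
\end{gather}
\end{theorem}
\begin{proof}
{\bf Step 1.} We find a minimizing sequence of solutions by means of the second boundary value problem, as in \cite{TW} and \cite{Z1}.

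Let $\mathcal K$ be the set of uniformly convex functions in $C^2(\bar\Omega)\cap C^\infty(\Omega)$. By \eqref{entropy}, $\inf_{\mathcal K}\FA$ is finite. Let $\phi\in\mathcal K\cap C^\infty(\bar\Omega)$ and $0<\epsilon<1$. By the theorem of Le \cite{Le}, for $p>2$ there is a uniformly convex $u\in W^{4,p}(\Omega)$ with
$$
S(u)=A\ \text{ in }\Omega,\qquad u=\phi,\quad w=\epsilon\ \text{ on }\p\Omega .
$$
By Schauder theory, $u\in\mathcal K$. Put $v=\phi-u$, and let $\tau$ be the unit tangent vector. On $\p\Omega$ we have $v_{\tau\tau}=\kappa v_\nu$, and so $u^{ij}\nu_i\nu_j=wu_{\tau\tau}=\epsilon(\phi_{\tau\tau}-\kappa v_\nu)$. Convexity of $\FA$ and integration by parts give
\begin{align*}
\FA(\phi)-\FA(u)&\geq\LA(v)-\int_\Omega u^{ij}v_{ij}\,d\mu\\
&=\epsilon\int_{\p\Omega}(\kappa v_\nu^2-\phi_{\tau\tau}v_\nu)\,dl
\geq-\epsilon\int_{\p\Omega}\frac{\phi_{\tau\tau}^2}{4\kappa}\,dl .
\end{align*}
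Let $\phi$ run through a minimizing sequence, and choose $\epsilon_k\to0$ fast enough. After normalization we obtain a minimizing sequence $u_k\in\mathcal K$ with $S(u_k)=A$ and $w_k|_{\p\Omega}=\epsilon_k$. By \eqref{min2} and uniform stability, $\int_{\p\Omega}u_k\,d\sigma\leq C$.

\smallskip
{\bf Step 2.} Let $M_k=\max w_k$ and $a_0=\max|A|$. The trace of $(D^2u_k)^{-1}$ is at least $2\sqrt{w_k}$. By \eqref{abreu-w}, the function $w_k+a_0\sqrt{M_k}\,\psi$ is therefore a subsolution of $u_k^{ij}\p_i\p_j$. Hence $w_k\leq\epsilon_k+a_0\sqrt{M_k}\,|\psi|$. It follows that $M_k\leq C$ and $w_k\leq\epsilon_k+Cd$.

The $u_k$ are locally uniformly Lipschitz. With Lemma \ref{lem-local}, we see that $\det D^2u_k$ lies between positive constants on each compact set. In dimension two these bounds imply interior bounds for all derivatives. This follows from the Alexandrov-Heinz strict convexity theorem and the estimates of \cite{CG} and \cite{Ca}; see \cite[Section 5.1]{D2}.

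So a subsequence converges in $C^\infty_{\rm loc}(\Omega)$ to a solution $u$ of \eqref{abreu} with $w\leq Cd$. By Lemma \ref{lem-compact} and \eqref{min2}, $u\in\C$ and $\LA(u)\leq2|\Omega|$. Fatou's lemma in \eqref{min1}, first as $k\to\infty$ and then as $t\to0$, gives \eqref{weak}.

\smallskip
{\bf Step 3.} Let $x_0\in\Omega$ with $d_0=d(x_0)$ small. Let $T$ be the linear map which multiplies the normal direction at the nearest boundary point by $cd_0$, and the tangent direction by $c\sqrt{d_0}$. For a fixed small $c$ we have $x_0+Tz\in\Omega$ whenever $|z|\leq2$. Put
$$
v(z)=d_0^{-1/4}u(x_0+Tz).
$$
By Theorem \ref{thm-holder} with $\alpha=1/2$, the oscillation of $v$ on $\{|z|\leq2\}$ is bounded. So $|\nabla v|\leq C$ on the unit disc. Also $S(v)=d_0^{1/4}A(x_0+Tz)$. Lemma \ref{lem-local} gives $d_0^{-1/2}d_0^3\det D^2u(x_0)\leq C$, which completes the proof of \eqref{det}.

\smallskip
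{\bf Step 4.} By \eqref{weak}, $u^{ij}\in L^1(\Omega)$. Consider the linear functional
$$
N(f)=\LA(f)-\int_\Omega u^{ij}f_{ij}\,d\mu
$$
on $C^\infty(\bar\Omega)$. It is nonnegative on convex functions, and it vanishes on $C_c^\infty(\Omega)$ by \eqref{abreu}. Let $\chi$ be a smooth convex function with $\chi(t)=t$ for $t\geq-1$ and $\chi$ constant for $t\leq-2$. Then $\psi_\delta=\delta\chi(\psi/\delta)$ is convex, equals $\psi$ near $\p\Omega$, and satisfies $|\psi_\delta|\leq2\delta$. Hence
$$
0\leq N(\psi)=N(\psi_\delta)\leq\LA(\psi_\delta)\leq C\delta ,
$$
so $N(\psi)=0$. For any $f$, both functions $M\psi\pm f$ are convex when $M$ is large. Thus $N(f)=0$.
\end{proof}

\section{\bf Isothermal coordinates}\label{sec-iso}

In this section $u$ is the function of Theorem \ref{thm-weak}. By the uniformization theorem there is an orientation preserving conformal diffeomorphism $X$ from the plane or the unit disc onto $(\Omega,u_{ij}dx_idx_j)$. In an oriented conformal coordinate system $(s,y)$ put
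$$
r=\sqrt{w\circ X},\qquad J=X_s\wedge X_y>0,
$$
where $\wedge$ is the determinant of two vectors. From now on $\nabla$, $D$ and $\Delta$, when applied to functions of $(s,y)$, refer to these coordinates.

\subsection{The equations}

\begin{lemma}\label{lem-eq}
Let $P=(u_1,u_2)\circ X$ and $e\in\mathbb R^2$. Then
\begin{equation}\label{gradient}
P_s\cdot e=\frac{e\wedge X_y}{r},\qquad P_y\cdot e=\frac{X_s\wedge e}{r},
\end{equation}
\begin{equation}\label{system}
\Delta X=\nabla\log r\cdot\nabla X,\qquad \Delta r=-\tfrac12A(X)J .
\end{equation}
For $f\in C^\infty(\Omega)$ and $F=f\circ X$,
\begin{equation}\label{operator}
\big((u^{ij}f_{ij})\circ X\big)J=r\Delta F-\nabla r\cdot\nabla F .
\end{equation}
The domain of $X$ is the disc.
\end{lemma}
\begin{proof}
Comparing area forms, we see that the pulled back metric is $(J/r)(ds^2+dy^2)$. So $P_s\cdot X_s=P_y\cdot X_y=J/r$ and $P_s\cdot X_y=P_y\cdot X_s=0$, which is \eqref{gradient}. The identity $P_{sy}=P_{ys}$ gives $\operatorname{div}(\nabla X/r)=0$, the first equation of \eqref{system}. Since $u^{ij}=(r/J)\nabla X^i\cdot\nabla X^j$, the chain rule gives \eqref{operator}. For $f=w$ the right side of \eqref{operator} is $2r^2\Delta r$. So \eqref{abreu-w} gives the second equation.

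If the domain were the plane, the flux of $\nabla r$ through large circles would tend to $-\frac12\int_\Omega A\,d\mu=-\frac12\int_{\p\Omega}d\sigma<0$. The circular means of $r$ would then tend to $-\infty$, although $r>0$.
\end{proof}

We write the points of the punctured disc as $e^{i(s+iy)}$ with $y>0$. All functions are $2\pi$-periodic in $s$, and all estimates below are for $0<y\leq1$. Since $X$ is proper, \eqref{det} shows that $r\to0$ uniformly as $y\to0$. It also gives
\begin{equation}\label{d-r}
d\circ X\leq Cr^{4/5}.
\end{equation}

\subsection{Estimates of $r$}

\begin{lemma}\label{lem-harnack}
Suppose that $|\nabla\log r|\leq M/\delta$ on a disc of radius $\delta$ centered at $z$. Then at $z$,
$$
\delta|\nabla X|\leq C(M)r^{2/5},\qquad\delta^2J\leq C(M)r^{6/5}.
$$
\end{lemma}
\begin{proof}
Let $d_0=d(X(z))$. Choose Euclidean coordinates in which $X(z)=(0,d_0)$ and the origin is a nearest boundary point. Since $\kappa>0$, we have $\Omega\subset\{x_2>c_0x_1^2\}$ with $c_0>0$ independent of $z$. Put
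\begin{equation}\label{Y}
Y_1=X^1/\sqrt{d_0},\qquad Y_2=X^2/d_0 .
\end{equation}
The three functions $Y_2$ and $Y_2\pm2\sqrt{c_0}\,Y_1+1$ are positive solutions of $\Delta F=\nabla\log r\cdot\nabla F$, and they are at most $2$ at $z$. By Harnack's inequality and the interior gradient estimate, $|Y|+\delta|\nabla Y|\leq C(M)$ on the concentric disc of radius $\delta/2$. Hence $\delta|\nabla X|\leq Cd_0^{1/2}$ and $\delta^2J\leq Cd_0^{3/2}$. Now use \eqref{d-r}.
\end{proof}

The exponent $6/5$ is larger than $1$. This allows us to treat the right side of the equation for $r$ as a perturbation, whatever the sign of $A$.

\begin{lemma}\label{lem-r}
We have $y|\nabla\log r|\leq C$ and $cy\leq r\leq Cy$.
\end{lemma}
\begin{proof}
Suppose that $y|\nabla\log r|\to\infty$ along a sequence of points. Their heights $y_k$ tend to $0$. On the disc $B_k$ of radius $y_k/2$ around the $k$-th point, let $z_k$ maximize $\operatorname{dist}(\cdot,\p B_k)|\nabla\log r|$. Put $N_k=|\nabla\log r(z_k)|$ and
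$$
r_k(z)=r(z_k+z/N_k)/r(z_k).
$$
Then $r_k(0)=|\nabla r_k(0)|=1$, and $|\nabla\log r_k|\leq2$ on discs whose radii tend to infinity. By \eqref{system} and Lemma \ref{lem-harnack} with $\delta=1/N_k$, on each compact set we have, for large $k$,
$$
|\Delta r_k|\leq C\big(\sup\nolimits_{B_k}r\big)^{1/5}r_k\to0 .
$$
So a subsequence converges in $C^1_{\rm loc}$ to a nonconstant positive harmonic function on $\mathbb R^2$. This is impossible, and the first assertion follows.

Lemma \ref{lem-harnack} now gives
\begin{equation}\label{super}
|\Delta r|\leq Cr^{6/5}y^{-2}.
\end{equation}
Multiply the equation for $r$ by $(r-\epsilon)_+$, which has compact support in the disc. Since $\int J=|\Omega|$, letting $\epsilon\to0$ shows that $\int|\nabla r|^2<\infty$.

Choose $y_0$ such that $|\Delta r|\leq r/(20y^2)$ for $y<y_0$. Choose $M$ such that $b=My^{9/10}\geq r$ at $y=y_0$. As $\Delta b=-\frac9{100}b/y^2$, we have
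$$
-\Delta(r-b)\leq\frac{r-b}{20y^2}\qquad\text{for }0<y<y_0 .
$$
The function $\varphi=(r-b)_+$ has finite energy and vanishes at $y=0$ and $y=y_0$. Test the last inequality with $(\varphi-\epsilon)_+$ and let $\epsilon\to0$. By Hardy's inequality,
$$
\int|\nabla\varphi|^2\leq\frac1{20}\int\frac{\varphi^2}{y^2}\leq\frac15\int|\nabla\varphi|^2 .
$$
Hence $r\leq My^{9/10}$, and \eqref{super} gives $|\Delta r|\leq Cy^{-23/25}$. Comparison with a large multiple of $y-y^{27/25}$ on $\{y<1/2\}$ yields $r\leq Cy$.

Finally, \eqref{super} now gives $\Delta r\leq C_1y^{-9/5}r$. For small $y$, the function $b=y+y^{11/10}$ satisfies $\Delta b\geq C_1y^{-9/5}b$. The maximum principle gives $r\geq cb$.
\end{proof}

\subsection{The boundary correspondence}

For $m\in\mathbb R$, let $E^m$ be the space of smooth periodic functions $v$ on $\{y>0\}$ such that
$$
|D^kv|\leq C_ky^{m-k}\qquad(0<y\leq1,\ k\geq0).
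$$
We have $E^mE^{m'}\subset E^{m+m'}$. For $0<\alpha<1$ put
$$
H^\alpha=\{v:\ D^2v\in E^{\alpha-1}\}.
$$
A function in $H^\alpha$ is $C^{1,\alpha}$ up to $y=0$, and it lies in $E^0$ together with its gradient.

By Lemmas \ref{lem-harnack} and \ref{lem-r}, $|\nabla X|\leq Cy^{-3/5}$ and $J\leq Cy^{-4/5}$. In fact
\begin{equation}\label{start}
\nabla X\in E^{-3/5},\qquad J\in E^{-4/5}.
\end{equation}
To see this, take a point at height $y_0$ and dilate the disc of radius $y_0/4$ around it by the factor $1/y_0$. The function $\tilde r=r/y_0$ and the map $Y$ of \eqref{Y} are then bounded in $C^1$, and $\tilde r\geq c$. They satisfy
$$
\Delta Y=\nabla\log\tilde r\cdot\nabla Y,\qquad
\Delta\tilde r=-\frac{d_0^{3/2}}{2y_0}\,A(\sqrt{d_0}\,Y_1,d_0Y_2)\,Y_s\wedge Y_y ,
$$
with $d_0\leq Cy_0^{4/5}$. Interior $W^{2,p}$ and Schauder estimates bound all derivatives of $Y$ at the center, which gives \eqref{start}.

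In particular $X$ extends continuously to the closed disc. Put $\gamma(s)=X(s,0)\in\p\Omega$. With
$$
Q=\Delta-y^{-1}\p_y,\qquad a=\log(r/y),
$$
the first equation of \eqref{system} becomes
\begin{equation}\label{QX}
QX=\nabla a\cdot\nabla X .
\end{equation}

\begin{lemma}\label{lem-linear}
Let $v$ be periodic, smooth for $y>0$ and continuous for $y\geq0$. Let $g=v(\cdot,0)$.

{\rm(a)} If $g=0$ and $\Delta v\in E^{\alpha-1}$ with $0<\alpha<1$, then $v\in H^\alpha$, $v/y\in E^0$ and $\nabla(v/y)\in E^{\alpha-1}$.

{\rm(b)} Suppose that $g\in C^\beta$ and $Qv\in E^{\beta-2}$. If $0<\beta<1$, then $\nabla v\in E^{\beta-1}$. If $1<\beta<2$, where $C^\beta$ means $C^{1,\beta-1}$, then $v\in H^{\beta-1}$.
\end{lemma}
\begin{proof}
(a) The difference quotients of $v$ in $s$ vanish at $y=0$, and their Laplacians are uniformly $O(y^{\alpha-2})$. The barrier $Cy^\alpha$ gives $|v_s|\leq Cy^\alpha$. Interior estimates on discs of radius $y/2$ give $v_s\in E^\alpha$. So $v_{ss}$, $v_{sy}$ and $v_{yy}=\Delta v-v_{ss}$ lie in $E^{\alpha-1}$. The function $yv_y-v$ vanishes at $y=0$ and has gradient in $E^\alpha$, so it lies in $E^{1+\alpha}$. The assertions on $v/y$ follow.

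(b) Let $\tilde g(s,y)=\int g(s-yt)\chi(t)\,dt$, where $\chi$ is an even mollifier. This extension leaves affine functions of $s$ unchanged. Subtracting the Taylor polynomial of $g$, we find $\tilde g_y\in E^{\beta-1}$, and $D^k\tilde g\in E^{\beta-k}$ for $k>\beta$. Thus $Q(v-\tilde g)\in E^{\beta-2}$. Since $Qy^\beta=-\beta(2-\beta)y^{\beta-2}$, the maximum principle gives $|v-\tilde g|\leq Cy^\beta$. Interior estimates give $v-\tilde g\in E^\beta$.
\end{proof}

By \eqref{start} and Lemma \ref{lem-linear}(a), $r\in H^{1/5}$ and $\nabla a\in E^{-4/5}$. Put $\rho(s)=r_y(s,0)$. This function is H\"older continuous, and it is positive by Lemma \ref{lem-r}.

\begin{lemma}\label{lem-gamma}
The map $\gamma$ is a positively oriented $C^{1,1/5}$ parametrization of $\p\Omega$, and
\begin{equation}\label{speed}
\sigma(\gamma)\,|\gamma'|=2\rho .
\end{equation}
\end{lemma}
\begin{proof}
Let $f\in C^\infty(\bar\Omega)$. By \eqref{system}, the right side of \eqref{operator} equals
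$$
\operatorname{div}(r\nabla F-2F\nabla r)-A(X)FJ .
$$
Integrate over the disc bounded by $\{y=\delta\}$ and let $\delta\to0$. Since $r|\nabla F|\leq Cy^{2/5}$, we obtain
$$
\int_\Omega u^{ij}f_{ij}\,d\mu=\int_0^{2\pi}2\rho f(\gamma)\,ds-\int_\Omega Af\,d\mu .
$$
By \eqref{natural}, $\gamma$ pushes $2\rho\,ds$ forward to $d\sigma$.

For $\theta\in\p\Omega$, the fiber $\gamma^{-1}(\theta)$ is the decreasing intersection of the compact connected sets $\overline{X^{-1}(\Omega\cap B_\epsilon(\theta))}$. So it is a nonempty connected subset of the circle. It has measure zero, because $\rho>0$ and $d\sigma$ has no atoms. Hence it is a point.

Thus $X$ is an orientation preserving homeomorphism of the closed disc onto $\bar\Omega$. The arc $\gamma([s_1,s_2])$ has $d\sigma$-measure $\int_{s_1}^{s_2}2\rho\,ds$, and the lemma follows.
\end{proof}

\subsection{Tangential derivatives}

\begin{theorem}\label{thm-tang}
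For all $k\geq0$ and $\alpha<1$ we have $\p_s^kr,\ \p_s^kX\in H^\alpha$. In particular $\rho$ and $\gamma$ are smooth.
\end{theorem}
\begin{proof}
If $\nabla X\in E^m$, then $QX\in E^{m-4/5}$ by \eqref{QX}. Starting from \eqref{start}, apply Lemma \ref{lem-linear}(b) successively with $\beta=\frac35,\frac45,\frac9{10},\frac{11}{10}$. This gives $X\in H^{1/10}$, so $J\in E^0$. By Lemma \ref{lem-linear}(a), $r\in H^\alpha$ and $\nabla a\in E^{\alpha-1}$ for all $\alpha<1$. By \eqref{speed}, $\gamma\in C^{1,\alpha}$. Lemma \ref{lem-linear}(b) then gives $X\in H^\alpha$. This is the case $k=0$.

Assume the assertion up to order $k$, and let $\frac12<\alpha<1$. Then
$$
\nabla\p_s^jX\in E^0\quad(j\leq k),\qquad\nabla\p_s^{k+1}X\in E^{\alpha-1}.
$$
Differentiating \eqref{system} gives $\Delta\p_s^{k+1}r\in E^{\alpha-1}$. The function $\p_s^{k+1}r$ is continuous up to $y=0$ and vanishes there. By Lemma \ref{lem-linear}(a), $\p_s^{k+1}r\in H^\alpha$, and $\nabla\p_s^ja\in E^{\alpha-1}$ for $j\leq k+1$. Hence $\rho\in C^{k+1,\alpha}$, and $\gamma\in C^{k+2,\alpha}$ by \eqref{speed}.

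Next, $\p_s^{k+1}X$ is continuous up to $y=0$, with boundary values in $C^{1,\alpha}$. Differentiating \eqref{QX} gives $Q\p_s^{k+1}X\in E^{2\alpha-2}$. By Lemma \ref{lem-linear}(b), $\p_s^{k+1}X\in H^{2\alpha-1}$. Since $\alpha$ can be arbitrarily close to $1$, the induction is complete.
\end{proof}

\section{\bf Proof of Theorems \ref{thm-reg} and \ref{thm-ex}}\label{sec-proof}

We first determine the boundary expansion.

\begin{theorem}\label{thm-exp}
The function $u$ of Theorem \ref{thm-weak} satisfies \eqref{expansion} and \eqref{remainder}.
\end{theorem}
\begin{proof}
Let $\OO^m$ denote any function $v$ with
$$
|(y\p_y)^p\p_s^qv|\leq C_{p,q,\epsilon}\,y^{m-\epsilon}\qquad\text{for all }p,q\geq0,\ \epsilon>0 .
$$
For $m>-1$, integration from $0$ to $y$ maps $\OO^m$ to $\OO^{m+1}$. Put $\Lambda=\log(1/y)$. We write $e_0,e_1,\dots$ for smooth scalar or vector functions of $s$.

\smallskip
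{\bf Step 1.} By Theorem \ref{thm-tang} and Lemma \ref{lem-linear}(a), the functions $\nabla X$, $D^2X$, $\nabla r$ and $\nabla a$ are $\OO^0$. By \eqref{QX},
$$
X_y=y(\Delta X-\nabla a\cdot\nabla X)=\OO^1 .
$$
So $X=\gamma+\OO^2$ and $J=\OO^1$. Also $r=\OO^1$. Hence $r_{yy}=-r_{ss}-\frac12A(X)J=\OO^1$, and
$$
r=\rho y+\OO^3 .
$$
The equation $\operatorname{div}(\nabla X/r)=0$ now reads
$$
\p_y(X_y/r)=-y^{-1}(\gamma'/\rho)'+\OO^1 .
$$
Thus $X_y/r=(\gamma'/\rho)'\Lambda+e_0+\OO^2$. Integrating again, we obtain
\begin{equation}\label{X-exp}
X=\gamma+y^2\Big(\tfrac12\rho\,(\gamma'/\rho)'\Lambda+e_1\Big)+\OO^4 .
\end{equation}

Let $(\xi,\eta)$ be adapted coordinates. Along $\p\Omega$ the gradient of $\xi$ is $-\nu/\sigma$, and $-\nu\cdot\gamma''=\kappa|\gamma'|^2$. By \eqref{X-exp} and Taylor's formula,
\begin{equation}\label{xi-exp}
\xi=y^2(\omega\Lambda+e_2)+\OO^4,\qquad\eta=\eta(\gamma(s))+\OO^2,\qquad
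\omega=\frac{\kappa|\gamma'|^2}{2\sigma}>0 .
\end{equation}
By \eqref{gradient} and \eqref{speed}, $P_y=-2\nu/(\sigma y)+\OO^1$, where $\nu$ and $\sigma$ are evaluated at $\gamma(s)$. So $P=2\Lambda\nu/\sigma+e_3+\OO^2$. Pairing with the vector field $\p_\xi$ gives
\begin{equation}\label{uxi}
u_\xi=-2\Lambda+e_4+\OO^2 .
\end{equation}

\smallskip
{\bf Step 2.} For small $y$, let $\mathcal R$ denote any function all of whose derivatives $(y\p_y)^p\p_s^q$, $p,q\geq0$, are $O(\Lambda^{-1}\log\Lambda)$. By \eqref{xi-exp},
$$
\log\xi=-2\Lambda+\log\Lambda+\log\omega+\mathcal R,\qquad
\log|\log\xi|=\log\Lambda+\log2+\mathcal R .
$$
A smooth function of $s$ is a smooth function of $\eta$ up to $\OO^2$. Therefore \eqref{uxi} can be written as
\begin{equation}\label{uxi2}
u_\xi=\p_\xi\big(\xi\log\xi-\xi\log|\log\xi|\big)+b_1(\eta)+\mathcal R
\end{equation}
with $b_1$ smooth.

Consider the Jacobian matrix of $(\eta,\log\xi)$ with respect to $(s,\log y)$. Its entries are bounded, together with all their derivatives $(y\p_y)^p\p_s^q$. Its determinant tends to $2(\eta\circ\gamma)'\neq0$ as $y\to0$. So the inverse matrix satisfies the same bounds. Since $|\log\xi|\sim2\Lambda$, it follows that
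$$
|(\xi\p_\xi)^p\p_\eta^q\mathcal R|\leq C_{p,q}\frac{\log|\log\xi|}{|\log\xi|}.
$$
Integrate \eqref{uxi2} from $\xi=0$, where $u$ is continuous by Theorem \ref{thm-holder}. This gives \eqref{expansion} and \eqref{remainder}, with $b_0=u(0,\cdot)$. For a fixed $\xi>0$, all terms of \eqref{expansion} other than $b_0$ are smooth in $\eta$. So $b_0$ is smooth as well.
\end{proof}

By \eqref{expansion} and \eqref{remainder}, the function $f=u-\xi\log\xi$ satisfies, for every $q$,
$$
\p_\xi\p_\eta^qf=O(\log|\log\xi|),\qquad\p_\xi^p\p_\eta^qf=o(\xi^{1-p})\quad(p\geq2).
$$
Hence $u\in\SD$.

\begin{proof}[Proof of Theorem \ref{thm-ex}]
Conditions (1) and (2) are equivalent by Lemma \ref{lem-stab}. Assume (2), and let $u$ be given by Theorem \ref{thm-weak}. We have just shown that $u\in\SD$, which gives (4). By \eqref{det} and Lemma \ref{lem-weak}(c), $u$ is a minimizer, which gives (3). Each of (3) and (4) implies (1) by Lemma \ref{lem-weak}(a),(b). The same lemma gives uniqueness.
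\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
If a minimizer exists, the data are uniformly stable. By Lemma \ref{lem-weak}, the minimizer differs from the function of Theorem \ref{thm-weak} by an affine function. Adding an affine function preserves \eqref{abreu}, the class $\SD$, and the form of \eqref{expansion} and \eqref{remainder}.
\end{proof}

\begin{remark}
From $w=r^2\sim\rho^2y^2$, \eqref{speed} and \eqref{xi-exp} we also get
$$
\det D^2u\sim\frac{\kappa}{\sigma^2}\,\frac{|\log d|}{d}\qquad\text{as }d\to0 .
$$
\end{remark}

\section{\bf Simple piecewise linear functions}\label{sec-chord}

Every $\Omega$ carries stable data. Put the origin at its centroid, and take $\sigma=x\cdot\nu$ and $A=2$. Then $\LA(f)=\int_\Omega x\cdot\nabla f\,d\mu$. This vanishes for affine $f$ and is at least $\int_\Omega f\,d\mu$ for normalized convex $f$.

For general $A\geq0$, the solvability of the problem is decided by a two-parameter family of inequalities. For polygons, reductions of this kind are due to Donaldson \cite{D1} and Wang-Zhou \cite{WZ}.

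\begin{theorem}\label{thm-chord}
Let $A\geq0$. Then \eqref{abreu} has a solution in $\SD$ if and only if $\LA$ vanishes on affine functions and $\LA(\ell_+)>0$ for every affine $\ell$ which changes sign in $\Omega$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm-ex}, it suffices to show that this condition implies stability. First, there is $\lambda>0$ such that
\begin{equation}\label{chord}
\LA(\ell_+)\geq\lambda\int_{\p\Omega}\ell_+\,d\sigma\qquad\text{whenever }\ell(0)\leq0 .
\end{equation}
Indeed, we may assume $|\nabla\ell|=1$. If $\max_{\bar\Omega}\ell$ is small, then $\ell_+$ is supported near $\p\Omega$ and \eqref{collar} applies. The remaining $\ell$ form a compact family.

Let $f\in C(\bar\Omega)$ be convex. Let $\Omega_N$ be an inscribed polygon with $N$ vertices, equally spaced in arc length. Let $f_N$ be the largest convex function on $\Omega_N$ which agrees with $f$ at the vertices. Then $f\leq f_N\leq\max f$. The creases of $f_N$ are noncrossing diagonals, so
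$$
f_N=\ell_N+\sum_i(\ell_{N,i})_+,\qquad\ell_{N,i}(0)\leq0,
$$
where each $\ell_{N,i}$ vanishes on one of these diagonals. We use this formula to extend $f_N$ to $\bar\Omega$. The affine functions $\ell_N$ support $f_N$ at $0$, so they are uniformly bounded on $\bar\Omega$.

Let $\theta$ lie on the arc of $\p\Omega$ cut off by a side of $\Omega_N$. The linearity cell adjacent to this side has a vertex $\theta'$ not on the side. The segment $\theta'\theta$ meets the side at a point $m$, and $|\theta-m|\leq C|m-\theta'|$ by the equal spacing. On this segment $f_N-f$ is concave. It vanishes at $\theta'$, and it is $o(1)$ at $m$ by the uniform continuity of $f$. Thus $f_N\leq f+o(1)$ uniformly on $\p\Omega$ as $N\to\infty$.

Since $A\geq0$, $f_N\geq-C$ and $|\Omega\setminus\Omega_N|\to0$, we deduce from \eqref{chord} that
$$
\LA(f)\geq\lambda\int_{\p\Omega}(f_N-\ell_N)\,d\sigma+\int_{\Omega_N}A(f_N-f)\,d\mu-o(1).
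$$
Suppose that $\LA(f)\leq0$. Then both integrals tend to $0$. Along a subsequence, $f_N$ therefore converges locally uniformly to an affine function $\ell\geq f$, and $f=\ell$ on $\{A>0\}\cap\Omega$. This set is nonempty, because $\int_\Omega A\,d\mu=\int_{\p\Omega}d\sigma$. So the convex function $f-\ell$ attains its maximum in $\Omega$, and $f$ is affine.
\end{proof}

\end{document}
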